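\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\P{\mathbb{P}}
\def\E{\mathbb{E}}\def\ol#1{\overline{#1}}\def\wt#1{\widetilde{#1}}\def\ot{\otimes}
\def\sO{\mathscr{O}}\def\sX{\mathscr{X}}\def\sG{\mathscr{G}}\def\sR{\mathscr{R}}\def\sN{\mathscr{N}}
\def\d{\delta}\def\pd{\partial}\def\G{\Gamma}\def\O{\Omega}\def\bj{\mathbf{j}}\def\fp{\mathfrak{p}}
\def\dR{\mathrm{dR}}\def\prim{\mathrm{prim}}\def\Per{\mathrm{Per}}\def\Hg{\mathrm{Hg}}
\def\Ext{\operatorname{Ext}}\def\Gr{\operatorname{Gr}}

\begin{document}

\title{CM Periods, Regulators and the Mumford--Tate Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

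\begin{abstract}
We show that the Mumford--Tate conjecture for mixed motives implies Beilinson's conjecture on the regulator map, for extensions of geometric origin, for $H^i(Y)(n)$ with $n>i$ and any smooth projective variety $Y$ over a number field. It also implies the corresponding conjectures of Bloch--Kato and Jannsen for almost all primes. Assuming in addition the period conjecture, we deduce that Hodge classes over $\ol\Q$ are de Rham rational and that the Gross--Deligne conjecture holds in every weight.
\end{abstract}

\maketitle

\section{Introduction}

The periods of a motive with complex multiplication are expected to depend only on its Hodge type. For an abelian CM field, the conjecture of Gross and Deligne \cite{gross} makes this explicit in terms of the gamma function. It is known for abelian varieties \cite{anderson}, \cite{deligne}, and Kahn and Otsubo \cite{ko} have recently refined it for motives of abelian type. Maillot--R\"ossler \cite{mr} and Fres\'an \cite{fresan} treated the determinant of the total cohomology of a variety with an automorphism of finite order. These methods do not reach an arbitrary CM piece of a cohomology group.

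Regulators are expected to give a rational structure on Deligne cohomology \cite{beilinson}. This is Borel's theorem \cite{borel} for number fields. Elsewhere, enough classes have been found only in special situations, such as modular curves \cite{beilinson} or Hecke characters of imaginary quadratic fields \cite{deninger}. Asakura and Otsubo \cite{ao} computed both invariants for certain fibered surfaces with CM, proving the period formula and, under a mild assumption, the non-vanishing of a regulator.

In this paper we construct regulators for arbitrary varieties and use them to determine periods. The main theorems are conditional on two standard conjectures, stated in Sect.~2.1: the Mumford--Tate conjecture (MT) for mixed motives, and a weak form (P) of Grothendieck's period conjecture. Neither asserts the existence of a cycle, an extension or a period relation.

\begin{thm}[Period formula, see Theorems \ref{dR} and \ref{GD}]\label{A}
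Assume {\rm(MT)} and {\rm(P)}. Then every Hodge class on a smooth projective variety over $\ol\Q$ is de Rham rational, and the Gross--Deligne conjecture holds.
\end{thm}

Let $E_0(M)$ be the group of extensions of geometric origin of $\Q$ by $M$ whose $\ell$-adic realizations split at all primes different from $\ell$.

\begin{thm}[Regulator theorem, see Sect.~5]\label{B}
Assume {\rm(MT)}. Let $Y$ be a smooth projective variety over a number field $k$, and let $M=H^i(Y)(n)$ with $n>i$ and $(i,n)\ne(0,1)$.
\begin{enumerate}
\item The regulator $E_0(M)\ot\R\to H^{i+1}_{\mathscr D}(Y_{/\R},\R(n))$ is an isomorphism.
\item For all but finitely many $\ell$, we have
$$E_0(M)\ot\Q_\ell\simeq H^1_f(k,M_\ell),\qquad H^1_f(k,M_\ell^\vee(1))=0.$$
\end{enumerate}
\end{thm}

Part (ii) is predicted by Bloch--Kato \cite{bk} and Jannsen \cite{jannsen}. Our extensions come from Milnor symbols whose residues vanish in the realizations. We do not show that the residues vanish in $K$-theory, and we prove nothing about $L$-values.

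A general theorem on relations among periods was announced this month \cite{openai}. We know it only through \cite{wang} and \cite{xiang}, which use special cases. We therefore keep both hypotheses explicit, and cannot say how far that work overlaps with Theorem \ref{A}.

The method is as follows. Let $X$ have dimension $d$. A symbol formed from $d+1$ sections is ramified at the primes dividing their resultant. When one section is much larger than the others, the resultant is often a product of small primes. The resulting linear relations let us prescribe regulators and ramification (Theorem \ref{symbols}, which is unconditional). Under (MT), the injectivity of the regulator in dimension less than $d$ kills the unwanted residues. This gives surjectivity in dimension $d$ and a bound for a Selmer group, which in turn gives injectivity in dimension $d$. Finally, (MT) forces the regulators attached to a Hodge class to be those of a number field, and (P) allows this only if the class is de Rham rational.

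Several ingredients are borrowed. Producing relations from smooth numbers is the idea of the index calculus. The $W$-trick and the correlation estimates follow Green--Tao \cite{gt}. The appendix combines the Tur\'an--Kubilius inequality with an argument in the spirit of Garland \cite{garland}. Lemma \ref{cheb} adapts an argument of Serre on locally trivial cohomology classes.

Sect.~2 introduces the mixed motives and symbols that we use. Sect.~3 counts smooth resultants, and Sect.~4 constructs the symbols. Theorems \ref{B} and \ref{A} are proved in Sect.~5 and Sect.~6. The appendix (Sect.~7), which can be read independently, proves a rigidity theorem needed in Sect.~4.

\subsection*{Notations}
The letters $p,q,\ell$ denote primes, and $\E$ denotes a mean. If $t$ is a tuple, $t_{\hat\imath}$ is obtained by omitting $t_i$. A function on a product of sets is \emph{low} if it is a sum of functions each independent of one variable. Equivalently, its alternating sum over every \emph{cube} $\prod_i\{t_i,t_i'\}$ vanishes.

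\section{Preliminaries}

\subsection{Realizations}
Varieties over number fields are regarded as varieties over $\Q$. Consider mixed Hodge structures $N$ with a real Frobenius $F_\infty$ and a Galois action on each $N_\ell=N\ot\Q_\ell$. Let $\sR$ be the abelian category of subquotients of direct sums of the objects $H^i(Y,Y')(j)$, for pairs of varieties over $\Q$.

Suppose that $N$ has weights $\le-2$ and $F^0N=0$. Put $E(N)=\Ext^1_\sR(\Q,N)$, a left exact functor of such $N$. An extension has a Hodge invariant in $N_\C/N$. Its imaginary part is the regulator
$$\rho\colon E(N)\to N^-_\R,$$
where $N^-$ is the $(-1)$-eigenspace of $F_\infty$. For $M$ as in Theorem \ref{B}, the target is the Deligne cohomology. Let $E_0(N)$ consist of the classes which vanish in $H^1(\Q_q,N_\ell)$ whenever $q\neq\ell$.

Our hypotheses are the following.
\begin{itemize}
\item[(MT)] For every object of $\sR$ and every $\ell$, the identity component of the Zariski closure of the Galois image is the Mumford--Tate group over $\Q_\ell$.
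\item[(P)] For every direct sum of objects $H^i(Y,Y')(j)$ over $\ol\Q$, the comparison isomorphism is $\ol\Q$-Zariski dense in its torsor under the Tannakian group of the de Rham--Betti realization.
\end{itemize}
See \cite{bc} for this torsor. Hypothesis (P) follows from Grothendieck's period conjecture for mixed motives.

\begin{lem}\label{inj}
Under {\rm(MT)}, the map $E(N)\ot\Q_\ell\to H^1(\Q,N_\ell)$ is injective.
\end{lem}
\begin{proof}
Finitely many classes define an extension of $\Q^n$ by $N$, and their $\Q_\ell$-linear relations are its Galois invariants. By (MT) these are combinations of Hodge classes. The Hodge classes span the invariants of an open subgroup and inject into $\Q^n$. Hence they are fixed by the whole Galois group and by $F_\infty$, and give relations in $E(N)$.
\end{proof}

\subsection{The setting}
Let $X$ be a smooth projective geometrically connected variety over $\Q$ of dimension $d\ge1$. We replace its polarization by a high power $\sO(1)$. Thus $\sO(1)$ separates as many jets as we need, the degree $r$ is large compared with $d$, and the vanishing cohomologies below have rank $\ge2$. Let $\sX$ be the closure of $X$ in the projective space over $\Z$. Fix an integer $e$ large compared with $r$, and a general section $h$ of $\sO(1)$.

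For a set $J$ of integral sections of $\sO(1)$ or $\sO(e)$, let $Z(J)\subset\sX$ be its zero scheme and $D_J=Z(J)_\Q$. Call $J$ \emph{transversal} if $D_I$ is smooth of codimension $|I|$ for all $I\subset J$. In that case put $U_J=X\setminus\bigcup_{j\in J}D_j$. Let $N_J$ be the quotient of $H^d(U_J)(d+1)$ by the cup products of classes from $X$ with one or more classes of units. Put
$$N_\emptyset=V_\emptyset=H^d_\prim(X)(d+1),\qquad V_I=H^{d-|I|}_{\mathrm{van}}(D_I)(d+1-|I|).$$
In the weight spectral sequence, $H^{d-|I|}(D_I)$ is the sum of its vanishing part and the part coming from $X$. By the Lefschetz theorems, the latter parts contribute exactly the cup products just removed. Hence
\begin{equation}\label{gr}
\Gr^WN_J=\bigoplus_{I\subset J,\ |I|\le d}V_I .
\end{equation}
In particular $N_I\subset N_J$ for $I\subset J$, and $N_J$ has a linear splitting compatible with all the $N_I$.

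\begin{lem}\label{mono}
Let $1\le|I|\le d$ and let the sections in $I$ vary. Over any coefficient field of characteristic $0$, a sub-local system $N'\subset N_I$ with non-zero image in $V_I$ equals $N_I$.
\end{lem}
\begin{proof}
We use Lefschetz theory \cite{lamotke}. The $V_{I'}$ with $I'\ne\emptyset$ are absolutely irreducible, non-trivial and pairwise non-isomorphic. Let $I'=I\setminus\{j\}$. The quotient $N_I/\sum_{i\in I'}N_{I\setminus\{i\}}$ is an extension of $V_I$ by $V_{I'}$. It is a quotient of the middle homology of $(D_{I'},D_I)$, so it is generated by thimbles. By the Picard--Lefschetz formula, the image of $N'$ contains every thimble. If $I'=\emptyset$ we are done. Otherwise $V_{I'}$ occurs in $N'$ but not in $N_I/N_{I'}$, so $N'\supset N_{I'}$ by induction. This holds for every $j$.
\end{proof}

\subsection{Symbols and valuations}
Put $\Xi_J=\bigwedge^{d+1}(\sO(U_J)^\times\ot\Q)$. A symbol has a class in $E(N_J)$, given by the relative cohomology of the corresponding map $U_J\to\mathbb G_m^{d+1}$. This class is zero if one entry is constant.

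Consider the valuations $v$ of $\Q(X)$ with values in the lexicographically ordered group $\Z^{d+1}$ whose center on $\sX$ is a closed point. For a tuple $t=(t_0,\dots,t_d)$ of sections or functions, define a function $\d(t)$ of $v$ by
$$\d(t)(v)=\det\bigl(v(t_0),\dots,v(t_d)\bigr),$$
using a trivialization of $\sO(1)$ at the center. Let $\d_x(t)$, resp. $\d_q(t)$, be the part supported on the valuations centered at $x$, resp. above $q$. Thus $\d_x(t)=0$ if some $t_i$ is a unit at $x$. We write $\pd$ for the linear map that $\d$ induces on $\Xi_J$.

\begin{lem}\label{val}\
\begin{enumerate}
\item If $\sum_{i=0}^{d+1}a_it_i=0$ with units $a_i$ at $x$, then $\sum_i(-1)^i\d_x(t_{\hat\imath})=0$.
\item If $q^n$ vanishes on $Z(t^0)\ot\Z_q$, then $\d_q$ is low on the tuples $t\equiv t^0\pmod{q^{n+1}}$.
\item If $\pd\xi$ vanishes above $q\ne\ell$, then the class of $\xi$ in $H^1(\Q_q,N_{J,\ell})$ is zero. If $j\in J$ and $\pd\xi$ vanishes at the valuations whose first component is $\mathrm{ord}_{D_j}$, then $\xi$ maps into $E_0(N_J/N_{J\setminus\{j\}})$.
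\end{enumerate}
\end{lem}
\begin{proof}
(i) Two of the $v(t_i)$ coincide, so the matrix with rows $(1,v(t_i))$ is singular.

(ii) For each $v$ above $q$, some $v(t_i^0)\le nv(q)$. Then $v(t_i)$ does not depend on $t_i$.

(iii) After an alteration \cite{dejong}, we may assume that $U_{J,\Q_q}$ is the complement of a strict normal crossing divisor in a regular proper $\Z_q$-scheme. By purity, $H^{d+1}(U_{J,\Q_q},\Q_\ell(d+1))$ is built from subquotients of the groups $H^a(\mathscr Y,\Q_\ell(a))$, with $\mathscr Y$ a stratum of dimension $a$. These vanish for $a>0$ by proper base change and weights. The components with $a=0$ are values of $\pd\xi$. For the second assertion, apply this to the residue of $\xi$ along $D_j$. Local triviality passes to subobjects, because all the representations involved have $H^0(\Q_q,-)=0$ by weights.
\end{proof}

We mostly use (i) in the following form. Suppose that any $d+1$ of $q,t_0,\dots,t_d$ form a regular system of parameters at $x$. Then
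\begin{equation}\label{OS}
\d_x(t)=\sum_{i=0}^d(-1)^i\d_x(q,t_{\hat\imath}).
\end{equation}

\subsection{Generic grids}
From now on, $t_0$ is a section of $\sO(e)$ and $t_1,\dots,t_d$ are sections of $\sO(1)$. Let $R(t)$ be their resultant, and put
$$\xi(t)=\{t_0/h^e,t_1/h,\dots,t_d/h\},\qquad\rho(t)=\rho(\xi(t)).$$
The regulator $\rho(t)$ makes sense for real $t$ and is invariant under scaling of the entries. The alternating sum of $\xi(t)$ over a cube does not involve $h$. Therefore the components of $\rho(t)$ in the $V_I$ with $h\in I$ are low.

A \emph{grid} is a family $(t_{ij})$, $0\le i\le d$, $1\le j\le K$, which is transversal together with $h$. Its \emph{nodes} are the tuples $t_\bj=(t_{ij_i})_i$.

\begin{lem}\label{grid}
For large $K$ there is a real grid with the following property. Let $a,b$ be low functions of $\bj$ and let $\Phi_\infty$ be a linear form such that
\begin{equation}\label{gridrel}
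\Phi_\infty(\rho(t_\bj))+a(\bj)+b(\bj)\log|R(t_\bj)|
\end{equation}
vanishes for all $\bj$ with at most one exception. Then it vanishes for all $\bj$, we have $b=0$, and $\Phi_\infty$ vanishes on every $(N_{t_\bj})^-_\R$.
\end{lem}
\begin{proof}
Locally, the Hodge invariant of $\xi(t_\bj)$ lifts to a holomorphic vector $\zeta_\bj$ with $\rho(t_\bj)=-i\zeta_\bj^-$ at real points. The property is the non-vanishing of some minors, which are polynomials in the $\zeta_\bj$ and the $\log R(t_\bj)$.

Take a small loop around a general point of $R(t_\bj)=0$. It acts trivially on all $N_I$ with $|I|\le d$, and on the symbols and resultants of the other nodes. It translates $(\zeta_\bj,\log R(t_\bj))$ by some $(\sigma,2\pi i)$. The alternating sum over a cube shows that $\sigma\in N_{t_\bj}$. The component of $\sigma$ in each top piece $V_I$ of $N_{t_\bj}$ is non-zero, being the class of one point of $D_I$. By Lemma \ref{mono}, the conjugates of $\sigma$ span $N_{t_\bj}$, which has no trivial quotient. So the conjugate loops give a Zariski dense set of translations in $N_{t_\bj,\C}\oplus\C$.

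It therefore suffices to verify the property for one choice of values, in which $\log R(t_\bj)$ and the component of $\rho(t_\bj)$ in $N^-_{t_\bj}$ are arbitrary. Color the nodes at random with colors $0$, $1$ and $(i,n)$. Assign to these colors the values $(0,0)$, $(1,0)$ and $(0,\gamma)$ respectively, where $\gamma$ is the $n$th basis vector of $N^-_{(t_\bj)_{\hat\imath}}$. For large $K$, even after one node is removed, every color meets every line, and every node lies on a cube whose other corners have any prescribed color. Color $0$ now kills the low part of \eqref{gridrel}, color $1$ kills $b$, and the other colors kill $\Phi_\infty$.
\end{proof}

Fix such a grid and small balls $B_{ij}$ around its members. The property persists in these balls. It provides \emph{weights} $c_\bj\ne0$, depending continuously on the grid, which annihilate all the functions \eqref{gridrel}.

\section{Smooth Resultants}

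\subsection{Vertices and rows}
Fix an integral tuple $f=(f_1,\dots,f_d)$, transversal together with $h$, with $D_f$ irreducible and $f_i\in\R^\times B_{i1}$. Fix $f_0$ with $R(f_0,f)\ne0$, and a large prime $p$. A tuple modulo $p^2$ is \emph{tame} if any $d$ or fewer of its entries are transversal modulo $p$, and $Z(t)\ot\Z_p$ is empty or one reduced $\F_p$-point.

Let $B$ and then $A$ be large constants. Let $z\to\infty$ and $m=z^B$. Let $w\to\infty$ sufficiently slowly, and let $W$ be the prime-to-$p$ part of $w!$. ``Almost all'' means outside a set of measure $o(1)$.

A \emph{vertex} of index $i$ is an integral section $\equiv f_i\pmod W$ lying in some $mB_{ij}$, or in some $m^AB_{0j}$ if $i=0$. A \emph{mark} is a point $x\in\sX(\F_q)$ with $z\le q\le z^2$. We put $q_x=q$ and $u_x=\log q/\log z$.

Let $\Sigma$ be a set of marks over distinct primes, of size bounded in terms of $d$. The \emph{type} of a vertex prescribes its ball, its class modulo $p^2$, and a subset of $\Sigma$ on which it must vanish. All estimates will be uniform in the types. A \emph{row} is a tuple $s=(s_1,\dots,s_d)$ in which each $s_i$ is either a random vertex of a given type or is \emph{frozen}, that is, equal to $f_i$. Let $K_s$ be the coordinate algebra of $D_s$.

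\begin{lem}\label{hecke}
Given $C$, there is $\alpha>0$ such that almost all rows which are not entirely frozen satisfy the following for $z\le y\le z^2$.
\begin{enumerate}
\item $K_s$ is a field with Galois group $S_r$.
\item In each residue class of modulus $\le\log z$, the number of degree one primes of $K_s$ with norm in $[z,y]$ differs from the number of rational primes by $O(yz^{-\alpha})$.
\item If $\chi$ is a Hecke character of analytic conductor $\le m^C$ which does not factor through the norm to $\Q$, then $\sum_{z\le N\fp\le y}\chi(\fp)\ll yz^{-\alpha}$.
\end{enumerate}
\end{lem}
\begin{proof}
The Frobenius classes of $K_s$ at the primes in $[z,z^2]$ are equidistributed in $S_r$ up to $O(z^{-1/2})$, by Chebotarev's theorem over finite fields. They are pairwise independent up to $O(m^{-1/2})$, by the Chinese remainder theorem. Chebyshev's inequality gives (i) and (ii). It also shows that any given field occurs with probability $O(z^{-1/2})$.

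Call $(K_s,\chi)$ and $(K_{s'},\chi')$ related if the induced representations of the Weil group of $\Q$ have a common constituent $\pi$, up to a twist by $|\cdot|^{i\tau}$. For characters as in (iii) we have $\dim\pi\ge2$, and $\pi$ becomes reducible over $K_{s'}$. Since $K_{s'}$ has no intermediate fields, it corresponds to a subgroup of index $r$ in the closure of the image of $\pi$. That group has a bounded number of topological generators. So each pair is related to pairs over only $O(1)$ fields.

If (iii) fails for a proportion $z^{-1/10}$ of the rows, we can thus choose $z^{1/20}$ mutually unrelated pairs $(K_j,\chi_j)$ violating it for the same $y$, after rounding $y$. For squarefree $n$ prime to the ramification, put $a_j(n)=\sum_{N\mathfrak n=n}\chi_j(\mathfrak n)$; otherwise put $a_j(n)=0$. For $j\ne j'$, the Dirichlet series of $a_j\ol{a_{j'}}$ is a product of entire Hecke $L$-functions and a factor which is $m^{o(1)}$ for real part $\ge3/4$. Its smoothed partial sums of length $N$ are therefore $O(N^{3/4}m^{O(1)})$.

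Take $N=y^k$ with $k$ a large constant. By duality,
$$\sum_j\Bigl|\sum_{n\in\mathcal S}a_j(n)\Bigr|^2\le N^{2+o(1)}$$
for every $\mathcal S\subset[1,N]$. Let $\mathcal S$ consist of the products of $k$ distinct primes in $[z,y]$. Each inner sum is then $\gg Nz^{-k\alpha}$, which is a contradiction for small $\alpha$.
\end{proof}

\subsection{Correlations}
Call $t=(g,s)$ \emph{smooth} if $Z(t)\ot\Z[1/w!]$ is reduced and consists of marks over distinct primes. Let $\kappa_s$ be the residue of $\zeta_{K_s}$, and $\zeta_{s,q}$ its Euler factor at $q$ evaluated at $1$. Let $\beta_{s,q}$ be the proportion of $g$ modulo $q$ without zeros on $Z(s)\ot\F_q$. Put
$$n_s=\kappa_s\log z\prod_{q\le w}\zeta_{s,q}^{-1}\prod_{q>w}(\zeta_{s,q}\beta_{s,q})^{-1}$$
if $K_s$ is a field and $Z(s)$ is finite over $\Z[1/w!]$, and $n_s=0$ otherwise. Put $\nu(t)=n_s$ for smooth $t$ and $\nu(t)=0$ otherwise.

Suppose that the types make $t$ tame. Remove from $|R(t)|$ the primes $\le w$, and one factor $q_x$ for each $x\in\Sigma$ forced to lie on $Z(t)$. Write the result as $z^{L(t)}$. Then $L=U+o(1)$ for a constant $U\asymp AB$. For a smooth function $\O$ on $[1,2]^k$, put
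$$\nu_\O(t)=\nu(t)\sum\O(u_{x_1},\dots,u_{x_k}),\qquad
\langle\O\rangle=\int_{\sum u_a=U}\O(u)\,\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k}.$$
The sum runs over the orderings of the marks of $Z(t)$ outside $\Sigma$, and is empty unless there are $k$ of them. Note that $\nu$ is a finite sum of functions $\nu_\O$.

\begin{ppn}\label{corr}
Let $s^1,\dots,s^n$ be distinct rows, possibly sharing vertices, with $n$ bounded in terms of $d$ and all $(g,s^a)$ tame. If $A$ is large, then
$$\E_{s^1,\dots,s^n}\Bigl|\E_g\prod_a\nu_{\O_a}(g,s^a)-\prod_a\langle\O_a\rangle\Bigr|^2=o(1).$$
The required size of $A$ does not depend on $f$, $p$ or the radii of the balls.
\end{ppn}
\begin{proof}
\emph{An upper bound.} We have $\kappa_s\log z\ll\zeta_{K_s}(1+1/\log z)$, since the discriminant is $z^{O(1)}$. Hence
$$n_s\ll\prod_{w<q<z}\beta_{s,q}^{-1}\ll(\log z)^r.$$
In particular, events of probability $z^{-c}$ can be ignored. The upper bound sieve in the variable $g$ gives
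$$\E_g\prod_a\nu(g,s^a)\ll\mathfrak S:=\prod(1+C/q),$$
the product being over the primes $q>w$ at which two rows meet. There are $O(\log m)$ such primes, and a given $q\le\log m$ is one of them with probability $O(1/q)$. By the Chinese remainder theorem, $\mathfrak S$ has bounded moments and is $1+o(1)$ almost always. So we may discard any set of configurations of small measure.

\emph{Generic configurations.} Let $Z$ be the union of the $Z(s^a)$. We may assume that for every $q>w$, the scheme $Z\ot\F_q$ is finite and each row has a point above $q$ at which $Z$ is \'etale and which lies on no other row. Indeed, as $r$ is large, this fails only in codimension $\ge2$. Primes up to $m^{1/2}$ are then handled by direct counting. Larger primes are handled by the geometric sieve \cite[Theorem 3.3]{bhargava}: a proportion $O(m^{-1/2})$ of the points of a box of size $m$ reduce into such a locus modulo a prime $>m^{1/2}$. We may also assume that the conclusions of Lemma \ref{hecke} hold, and that the rows stay apart by a fixed distance at $\infty$ and at the primes $\le w$.

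\emph{The main term.} Put $\mathcal K=\prod_aK_{s^a}$. Since $e$ and $A$ are large, restriction to $Z$ maps the $g$ onto the points of a lattice coset in a region of $\mathcal K\ot\R$, with an asymptotic density. Let $\phi$ be this density on the adeles of $\mathcal K$. Multiply it, for each $q>w$, by the condition that $g$ has no zero on the rows above $q$ except the simple zeros prescribed by $\Sigma$. Up to a negligible error, the mean over $g$ is
$$\prod_an_{s^a}\sum_{(\fp)}\prod_a\O_a\sum_{\gamma\in\mathcal K^\times}\phi(\gamma/\varpi).$$
Here $(\fp)$ runs over tuples of degree one primes with norms in $[z,z^2]$, and $\varpi$ is the product of their uniformizers.

Approximate $\phi_\infty$ from above and below by smooth functions. Expand the $\O_a$ in Fourier series, and the inner sum in characters of the idele class group. Only $m^{O(1)}$ characters of the norm one subgroup matter. Their conductors are $m^{O(1)}$, and both exponents are independent of $A$.

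Suppose that the component of a character at some row which is not entirely frozen does not factor through the norm. That row has at least $U/2$ primes, so Lemma \ref{hecke} (iii) saves a factor $z^{-\alpha U/3}$. These characters are negligible for large $A$.

The other characters are unramified at each $q>w$. Indeed, they are trivial on the units of $Z\ot\Z_q$, and the units at the \'etale points chosen above have all of $\Z_q^\times$ as norms. To these characters we apply Lemma \ref{hecke} (ii) and the prime number theorems of Dirichlet and Hecke, the latter for the fixed field $K_f$. Only the characters trivial on the norm one ideles survive. By the class number formula, they contribute
$$\prod_a\frac{n_{s^a}\langle\O_a\rangle}{\kappa_{s^a}\log z}\cdot\prod_q\Bigl(\prod_a\zeta_{s^a,q}\int\phi_q\Bigr).$$
Here $\int\phi_q=1$ for $q\le w$. For $q>w$ it equals $\prod_a\beta_{s^a,q}$, up to a factor $1+O(1/q)$ when two rows meet above $q$ or $q$ lies under $\Sigma$. The proposition follows.
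\end{proof}

\section{Construction of Symbols}

\begin{thm}\label{symbols}
There are a non-empty open cone of real $d$-tuples and a dense Zariski open set $\sG$ with the following property. Let $f$ be an integral tuple in both, with $D_f$ irreducible. Let $p$ be a large prime which splits completely in $K_f$, and let $x,x'\in Z(f)(\F_p)$. For any $\zeta\in(N_f)^-_\R$ and $c\in\R$, there exist a transversal set $J\supset f$ and $\xi\in\Xi_J\ot\R$ with
$$\rho(\xi)=\zeta,\qquad\pd\xi=c\,\bigl(\d_x(p,f)-\d_{x'}(p,f)\bigr).$$
\end{thm}

\subsection{Reciprocity laws}
We choose the constants in this order: $\eta$ as in Proposition \ref{rigid}, then $B$ and $A$, then $\theta$. Finally we shrink the balls so that the weights $c_\bj$ vary by less than $\theta$. The cone is the one generated by the $B_{i1}$.

For each ball and each class modulo $p^2$, sample $z^{B'}$ vertices at random, where $1\ll B'\ll B$. Let $J$ consist of these vertices, $f$ and $h$. With probability $1-o(1)$ the set $J$ is transversal. There are only $z^{O(1)}$ types. So by Hoeffding's inequality the sample inherits the correlation estimates of Proposition \ref{corr}, and the independence of passing through boundedly many marks. From now on, vertices are taken from such a sample.

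Let $\Phi_\infty$ and $\Phi$ be real linear forms, on $(N_J)^-_\R$ and on functions of valuations, such that
$$\Phi_\infty(\rho(\xi))+\Phi(\pd\xi)=0\qquad(\xi\in\Xi_J).$$
By duality, it suffices to show for large $z$ that
\begin{equation}\label{goal}
\Phi_\infty=0\ \text{ on }(N_f)^-_\R,\qquad\Phi\d_x(p,f)=\Phi\d_{x'}(p,f).
\end{equation}
All estimates below are uniform in $\Phi_\infty$ and $\Phi$. Put
$$\Psi=\Phi\d-\sum_{q\mid W}\Phi\d_q,\qquad\Psi_y=\Phi\d_y\quad(y\in\Sigma\cup\{p\}),\qquad\Psi^\circ=\Psi-\sum_y\Psi_y.$$
The difference $\pd\xi(t)-\d(t)$ is low. By Lemma \ref{val} (ii), on every grid of vertices, in which $f_i$ may serve as $t_{i1}$, we have
\begin{equation}\label{recip}
\Psi=-\Phi_\infty\circ\rho+(\text{a low function}).
\end{equation}
Call a tuple \emph{null} if $\Psi$ and all the $\Psi_y$ vanish on it.

\subsection{Vanishing at almost all tuples}
For $I\subset\{1,\dots,d\}$, let $t^I$ be obtained from $t$ by freezing the entries in $I$. We need the following for $l=0$. The general case is required by the induction, because smooth tuples are sparse.

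\begin{ppn}\label{null}
Let $I\subsetneq I_1\subsetneq\dots\subsetneq I_l$ with $l\ge0$. Let $t$ be a random tuple of vertices of given types, such that $t^I$ and the $t^{I_a}$ are tame. Then $t^I$ is null for almost all $t$ with respect to the measure $\mu=\prod_a\nu(t^{I_a})\,dt$.
\end{ppn}
\begin{proof}
We use lexicographic induction on $(|I|,l)$. Each step adds at most one mark to $\Sigma$, so $|\Sigma|$ stays bounded. Call an index \emph{active} if it lies in $I_1\setminus I$, or if $l=0$ and it does not lie in $I$. The density of $\mu$ does not involve the active entries.

\emph{Step 1.} A \emph{neighbor} of $t^I$ is obtained by replacing some entries, at least one of them inactive, with new random vertices. We claim that almost all tame neighbors are null, even for the measure $(1+\nu(t^I))\mu$.

The factors $\nu$ which involve a replaced vertex can be integrated out. Indeed, their mean over the replaced vertices has bounded second moment by Proposition \ref{corr}, so sets of measure $o(1)$ remain so by Cauchy--Schwarz. What is left is an earlier case of the proposition. If a frozen entry was replaced, $I$ has become smaller. Otherwise $\nu(t^I)$ and $\nu(t^{I_1})$ have both disappeared.

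\emph{Step 2.} Fix the inactive entries. We apply the appendix to the product $T$ of the sets of active vertices, the balls serving as cells. The marks are those lying on the inactive entries, over primes not under $\Sigma$. We take $\Psi^\circ$ for $\Psi$ and put $F(t,x)=\Phi\d_x(t^I)$. We check conditions (a)--(e) of Sect.~7.2, outside a set of $(1+\nu)$-measure $o(1)$, for $\mu$-almost all inactive entries.

Condition (a) follows from the Lang--Weil estimate and Chebyshev's inequality, or from the prime ideal theorem for the row $f$. Condition (b) holds by the definition of smoothness.

For (c), we must define $\sigma$. Let $v_a=v'_a-v'_{a+1}$, with indices modulo $k$, where the $v'_a$ are independent with a fixed smooth density supported near $0$. Each $v_a$ has the same even density $\gamma$. Given $u_0\in[1,2]$, put $V=U-u_0$ and $u_a=V/k+v_a$ for $1\le a\le k$. Mix the two values $k=\lfloor2U/3\rfloor$ and $k=\lfloor2U/3\rfloor+1$ with signed coefficients, affine in $V$, of total mass $1$ and mean $2V/3$. By Taylor's formula, the densities of $u_1,\dots,u_k$ add up to
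$$\bigl(V\lambda(u)+O(1/U)\bigr)\frac{du}u,\qquad\lambda(u)=\tfrac23\,u\,\gamma(u-\tfrac32).$$
Write the two signed laws as $\O_k(u_0;u)\,du_1\cdots du_{k-1}/(u_1\cdots u_k)$. Put $\sigma(t,x)=\sum_k\nu_{\O_k(u_x;\cdot)}(t^I)$, with $x$ added to $\Sigma$, and put $\lambda_x=\lambda(u_x)$.

The fourth power of the operator norm of a kernel is at most its mean product over the corners of rectangles. Expanding this mean, and the mean square of the means along lines, we obtain (c) from Proposition \ref{corr}, with tolerance $o(1)$. We choose $A$ so that the term $O(1/U)$ is less than $\eta$. The exceptional faces have $\nu$-measure $o(1)$, as in Step 1.

For (d), add $x$ to $\Sigma$ and complete a cube in the active directions to a cube in all directions. Almost always, $\Phi\d_x$ is low on it by \eqref{OS} and vanishes at the new corners by Step 1. So the alternating sum over the original cube vanishes.

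For (e), complete a grid in the same way. Almost always, the $\Psi_y$ are low on it by \eqref{OS}, so $\Psi^\circ$ satisfies \eqref{recip}. It vanishes at the new nodes. A low function of the active entries, extended by zero, is low on the whole grid. So the weights $c_\bj$ of the original nodes annihilate $\Psi^\circ$ and every $bL$.

Lemma \ref{clean} and Proposition \ref{rigid} now give $\Psi^\circ=bL$ almost everywhere, with $b$ low. Comparing with \eqref{recip} on a completed grid, Lemma \ref{grid} gives $b=0$ there. Hence $\Psi^\circ=0$ almost everywhere.

\emph{Step 3.} Fix $y\in\Sigma\cup\{p\}$. Complete $t^I$ to a grid by vertices of the same types away from $y$, but general at $y$, so that all nodes are tame and no other node has a zero at $y$. For $y=p$ this is possible by Bertini's theorem, as $p$ is large. Almost always, $\Psi=\sum_{y'}\Psi_{y'}$ at every node by Steps 1 and 2, and the terms with $y'\ne y$ are low. The weights annihilate $\Psi$, hence also $\Psi_y$. Since $\Psi_y$ is supported on one node, $\Psi_y(t^I)=0$.
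\end{proof}

In particular, $\Psi$ vanishes on some grid containing $f$. The first half of \eqref{goal} follows from \eqref{recip} and Lemma \ref{grid}.

\subsection{The fiber at $p$}
Choose a lift $\wt t_i\in J$ of every section $t_i$ modulo $p$ for $1\le i\le d$, with $f_i$ lifting its own class. Choose a vertex $g$ of index $0$ in every class modulo $p^2$. By Proposition \ref{null}, we can do this so that $\Phi\d_p(g,\wt t)=0$ whenever $(g,\wt t)$ is tame.

We apply Proposition \ref{rigid} to $T=H^0(\sX_{\F_p},\sO(1))^d$. The marks are now the points of $\sX(\F_p)$, with $q_x=p$ and $u_x=\lambda_x=1$. Let $\nu$ be the indicator function of the tuples which meet in $r$ distinct rational points. Put
$$\sigma=(r-1)!\,\nu,\quad L=U=r,\quad F(t,x)=\Phi\d_x(p,\wt t),\quad\Psi(t)=\Phi\d(p,\wt t).$$
Then $\Psi$ is low, because $\{p,\wt t_1/h,\dots,\wt t_d/h\}$ has regulator zero. Condition (b) is clear. Given a cube of transversal tuples through $x$, choose $g$ such that each $(g,\wt t)$ is tame with $x$ as its zero. Then \eqref{OS} shows that $F(\cdot,x)$ is low on this cube, which gives (d).

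Let one or two entries of a general tuple vary, keeping at most two of its zeros. The monodromy on the remaining zeros is the full symmetric group. For the four corners of a rectangle it is the product of four such groups, since the four discriminants are distinct. By constructibility, these statements hold for all tuples in a dense open set $\sG$ of transversal tuples, in characteristic $0$ and in all large characteristics. We also require transversality with $h$.

By the Lang--Weil estimate, (a) and (c) hold on $G=\sG(\F_p)$. Each face meeting $G$ is an affine space, so (f) holds too. Hence $F(f,x)$ does not depend on $x$. This proves \eqref{goal} and Theorem \ref{symbols}.\qed

\section{Regulators}

\subsection{Reduction to weight $d+1$}
\begin{lem}
Every $M$ in Theorem \ref{B} is a direct summand of a sum of objects $H^d_\prim(X)(d+1)$, with $X$ as in Sect.~2.2.
\end{lem}
\begin{proof}
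Subobjects of polarized objects are summands. Suppose first that $Y$ is geometrically connected over $\Q$ of dimension $i\ge1$, and put $j=n-i-1$. Multiplying $j$ times by the primitive class of $\P^1\times\P^1$ embeds $H^i_\prim(Y)(n)$ in $H^d_\prim(Y\times(\P^1)^{2j})(d+1)$.

For $i=0$, blow up $\P^2$ in two closed points with the given residue field. The differences of the exceptional curves embed $M$ in $H^2_\prim(n+1)$.

For $i\ge1$, we use induction on $i$ and the Lefschetz decomposition, and may assume $i\le\dim Y$. Then $H^i(Y)$ embeds in the cohomology of an $i$-dimensional linear section of the Weil restriction of $Y$ from its field of constants to $\Q$.
\end{proof}

So let $M=H^d_\prim(X)(d+1)$. We prove Theorem \ref{B} for $M$ by induction on $d$.

\subsection{A Selmer group}
Let $\ell$ be large. By Hilbert's irreducibility theorem \cite[\S10.6]{serre} with weak approximation \cite{ekedahl}, we can choose $f$ as in Theorem \ref{symbols} with two more properties. First, $f$ is transversal modulo $\ell$ with irreducible zero scheme. Second, the Galois image on $N_{f,\ell}$ contains the geometric monodromy.

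Put $N=N_f$ and $N^*=N_\ell^\vee(1)$. The weights of $N^*$ are $\ge0$, and $W_0=W_0N^*$ is the standard representation of $S_r$. By Lemma \ref{mono}, every non-zero subrepresentation of $N^*$ contains $W_0$.

\begin{lem}\label{cheb}
A class in $H^1(\Q,N^*)$, unramified almost everywhere, is zero if it vanishes at all large primes which split completely in $K_f$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be the corresponding extension of $\Q_\ell$ by $N^*$. Let $G$ be the Zariski closure of the Galois image over the normal closure of $K_f$, and let $\mathfrak g$ be its Lie algebra. A Frobenius $\varphi$ at a large split prime acts trivially on its weight zero part $\mathcal E_0$, which has dimension $r$. By Chebotarev's theorem, every element of $G$ has a fixed space of dimension $\ge r$.

The elements of $\mathfrak g$ which kill $N^*$ form a subrepresentation of $N^*$. If it were non-zero, it would contain some $0\ne\tau\in W_0$, and $\varphi\exp\tau$ would have a fixed space of dimension $r-1$. So it is zero. Elements of positive $\varphi$-weight kill $N^*$, so $\mathfrak g$ has weights $\le0$ and preserves $\mathcal E_0$.

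An open subgroup therefore preserves $\mathcal E_0$. Its split Frobenius elements have positive weights on $\mathcal E/\mathcal E_0$, so they fix $\mathcal E_0$. Hence $\mathcal E$ splits over a finite extension, and so over $\Q$.
\end{proof}

For a finite set $S$ of large split primes, let $\mathrm{Sel}_S\subset H^1(\Q,N_\ell)$ consist of the classes which vanish at all primes outside $S\cup\{\ell\}$. By Lemma \ref{cheb}, we can choose $S$ so that the dual Selmer group is zero.

We have $H^0(\Q_\ell,N^*)=0$, by the weights of the crystalline Frobenius and the irreducibility modulo $\ell$. Also $\dim H^1(\Q_p,N_\ell)=r-1$ for $p\in S$. The Greenberg--Wiles formula \cite[(8.7.9)]{nsw}, applied to $N$ and to $M$, gives
\begin{align}
\dim\mathrm{Sel}_S&=\dim N^-+(r-1)|S|,\label{gw1}\\
\dim H^1_f(\Q,M_\ell)&=\dim M^-+\dim H^1_f(\Q,M_\ell^\vee(1)).\label{gw2}
\end{align}

\subsection{Proof of Theorem \ref{B}}
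Let $\xi\in\Xi_J\ot\R$ be as in Theorem \ref{symbols}. We claim that its class lies in $E(N)\ot\R$.

Let $j\in J\setminus f$. The function $\pd\xi$ vanishes at the valuations beginning with $\mathrm{ord}_{D_j}$. By Lemma \ref{val} (iii), $\xi$ maps into $E_0(N_J/N_{J\setminus\{j\}})\ot\R$, and its regulator there is zero. Its components in the top pieces of \eqref{gr} are Kummer classes of units, so they vanish by Dirichlet's theorem. On the other pieces the regulator is injective on $E_0\ot\R$, by induction. Since $E_0$ is left exact, the image of $\xi$ is zero, and the claim follows.

If $c=0$ and $\zeta\in M^-_\R$, the same argument applies to every $j\in J$, and the class lies in $E_0(M)\ot\R$. Hence
\begin{equation}\label{surj}
E_0(M)\ot\R\to M^-_\R\quad\text{is surjective.}
\end{equation}

Let $E'\subset E(N)$ be spanned by the classes of rational symbols with $\pd$ supported above $S$. It maps to $\mathrm{Sel}_S$. Let $E''$ be its image in $E(N/M)$. On $E''$ we have the regulator. We also have the orders, at the primes above $S$, of the Kummer class in $(K_f^\times/\Q^\times)\ot\Q$. By Theorem \ref{symbols} and the claim, these map $E''\ot\R$ onto $(N/M)^-_\R\oplus(\R^{r-1})^S$.

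By Lemma \ref{inj}, the image of $\mathrm{Sel}_S$ in $H^1(\Q,(N/M)_\ell)$ thus has dimension at least $\dim(N/M)^-+(r-1)|S|$. The kernel contains $H^1_f(\Q,M_\ell)$. Now \eqref{surj}, Lemma \ref{inj} and \eqref{gw1} give
$$\dim M^-\le\dim E_0(M)\le\dim H^1_f(\Q,M_\ell)\le\dim M^-.$$
So equality holds throughout. Together with \eqref{gw2}, this proves the theorem.\qed

\section{Periods}

In this section we assume (MT) and (P).

\subsection{Hodge classes}
\begin{lem}\label{sub}
Let $H$ be a subquotient, compatible with the Hodge and de Rham structures, of an object as in {\rm(P)}. Then the Hodge classes of type $(0,0)$ form a de Rham--Betti subobject of $H$.
\end{lem}
\begin{proof}
Let $\gamma$ be a Hodge class. That the comparison isomorphism carries $\gamma$ into $F^0H_\dR\ot\C$ is a closed condition over $\ol\Q$. By (P) it holds on the whole torsor. So the subrepresentation of the Tannakian group generated by $\gamma$ lies in $F^0\cap W_0$. It is defined over $\Q$, hence consists of Hodge classes.
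\end{proof}

The extensions which span $E_0(M)$ in Sect.~5 are obtained from extensions defined by symbols, by splitting their quotients by $M$. By the lemma these splittings are de Rham rational. So the extensions carry de Rham structures, and the lemma applies to them.

\begin{thm}\label{dR}
Let $Y$ be smooth and projective over $\ol\Q$. Every Hodge class in $H=H^{2j}(Y)(j)$ lies in $H_\dR$.
\end{thm}
\begin{proof}
Let $\Hg\subset H$ be the space of Hodge classes. By Lemma \ref{sub} and a polarization, it is a direct summand compatibly with the de Rham structure. Choose a totally imaginary field of definition $k\subset\C$ over which the $\ell$-adic monodromy of $H$ is connected. By (MT), the Galois group of $k$ respects the projection to $\Hg$ and acts trivially on $\Hg$.

Fix a large $n$. Below, Hodge invariants are taken at the given embedding of $k$. Let $\beta_1,\dots,\beta_s$ be a basis of $E_0(H^0(\operatorname{Spec}k)(n))$. By Theorem \ref{B}, Lemma \ref{inj} and Soul\'e's theorem \cite{soule}, it is a basis of $H^1(k,\Q_\ell(n))$. The invariants $b_a\in\C/\Q(n)$ of the $\beta_a$ are linearly independent over $\Q$, by (MT).

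Let $\xi\in E_0(H(n))$ and project it to $\Hg(n)$. In a basis of $\Hg$, each coordinate of its Galois class is a $\Q_\ell$-combination of the $\beta_a$. As in Lemma \ref{inj}, (MT) shows that the coefficients are rational and that the same relation holds between the Hodge invariants. So the invariant of $\xi$ is
$$\sum_a\gamma_a\ot b_a\qquad\text{with }\gamma_a\in\Hg.$$

Consider the extension of $\Q\oplus\Hg^s$ by $\Hg(n)$ defined by $\xi$ and the $\Hg\ot\beta_a$. Since the $b_a$ are independent, its Hodge classes form a line, which projects onto the line spanned by $(1,-\gamma_1,\dots,-\gamma_s)$. By Lemma \ref{sub}, this line is a de Rham--Betti subobject. It is the graph of a morphism $\Q\to\Hg^s$, so all the $\gamma_a$ are de Rham rational.

By Theorem \ref{B} (i), the regulators of the $\xi$ span $\Hg\ot\R$. Hence the $\gamma_a$ obtained from the various $\xi$ span $\Hg$.
\end{proof}

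\subsection{Period formula}
Let $H$ be a Hodge substructure of the cohomology of a smooth projective variety over $\ol\Q$. Suppose that it has dimension one over a subfield of $\Q(\mu_N)$ acting by Hodge endomorphisms. By Theorem \ref{dR}, the eigenline $H^{(h)}$ attached to $h\in(\Z/N\Z)^\times$ is defined over $\ol\Q$ in de Rham cohomology. Let $p(h)$ be its Hodge degree and $\Per(H^{(h)})$ its period. We use the conventions of \cite{ao}.

\begin{thm}\label{GD}
Let $\varepsilon\colon(\Z/N\Z)\setminus\{0\}\to\Q$ satisfy $p(h)=\sum_a\varepsilon(a)\{-ha/N\}$ for all $h$. Then
$$\Per(H^{(h)})\sim_{\ol\Q^\times}\prod_a\G\left(\left\{\frac{ha}N\right\}\right)^{\varepsilon(a)}.$$
\end{thm}
\begin{proof}
Extend the coefficients to $\Q(\mu_N)$. The formula holds for the Tate structure with $\varepsilon=[a]+[-a]$, by the reflection formula. It holds for the pieces of $H^1$ of the Fermat curve with $\varepsilon=[a]+[b]-[a+b]$, by the beta integral. These functions span all $\varepsilon$ over $\Q$.

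So a tensor power of $H$ has the same Hodge types as the corresponding tensor product of these structures and their duals. The two are then isomorphic as Hodge structures with coefficients. The isomorphism is de Rham rational by Theorem \ref{dR}.
\end{proof}

\section{Appendix: Rigidity of Additive Functions}

\subsection{Marks and faces}
Let $T=\prod_{i\in\mathcal A}T_i$ be a product of finite probability spaces, each divided into $K$ cells of equal mass. We are given a finite set of \emph{marks} $x$, with integers $q_x\ge z$ and subsets $T_{i,x}\subset T_i$. In each cell, the events $T_{i,x}$ have probability $1/q_x$ and any four are independent. We allow errors bounded by a large negative power of the number of marks times $\max q_x$, and omit them.

Put $T_x=\prod_iT_{i,x}$, and put $T_*=T$ for a dummy symbol $*$. If $t\in T_x$, we call $x$ a mark of $t$. Let $n(t)$ be the number of marks of $t$. For a function of pairs $(t,x)$ with $t\in T_x$, put $\|P\|^2=\sum_x\int_{T_x}P^2$.

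A \emph{face} is a subset of some $T_x$, or of $T_*$ (an unmarked face), obtained by fixing the entries $t_I$ for a proper subset $I\subset\mathcal A$. It is a \emph{line} or a \emph{plane} if one or two entries remain free. An unmarked face, and each face obtained from it by adding a mark, is \emph{sparse} if the mean of $n$ on the unmarked face is $\le2$. By independence, $n$ has bounded fourth moment on sparse unmarked faces and bounded third moment on sparse marked faces.

\begin{lem}\label{indep}
Let $P(t_I,x)$ and $Q(t_{I'},x)$ be supported on sparse faces, and put $\ol P=\E(\sum_xP\mid t_I)$, $\ol Q=\E(\sum_xQ\mid t_{I'})$. Then
$$\sum_{x\ne x'}\int_{T_x\cap T_{x'}}P(t,x)Q(t,x')=\int_T\ol P\,\ol Q+O(z^{-1/2}\|P\|\|Q\|).$$
For a function $Q(t_{I'})$ without mark, $\sum_x\int_{T_x}PQ=\int_T\ol PQ+O(z^{-1/2}\|P\|\|Q\|)$. The same holds within each product of cells.
\end{lem}
\begin{proof}
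Fix $t_{I\cap I'}$. Group the other entries into the blocks $I\setminus I'$, $I'\setminus I$ and the rest. Let $a_x,b_x,c_x$ be the probabilities of the condition $x$ in these blocks. Since $I$ and $I'$ are proper, $a_xc_x\le1/z$ and $b_xc_x\le1/z$. Write the indicator functions on the first two blocks as $a_x(1+e_x)$ and $b_x(1+e'_x)$. With $P_x=P(\cdot,x)$, we have $\|P\|^2=\sum b_xc_x\|P_x\|^2$, and the left side is
$$\sum_{x\ne x'}b_xc_xa_{x'}c_{x'}\langle P_x,1+e_{x'}\rangle\langle Q_{x'},1+e'_x\rangle.$$
The $e_{x'}$ are orthogonal, even on the set where the condition $x$ holds. So Bessel's inequality gives
$$\sum_{x'\ne x}a_{x'}\langle P_x,e_{x'}\rangle^2\le a_x\|P_x\|^2,\qquad\sum_xb_x\langle\ol Q,e'_x\rangle^2\le\|\ol Q\|^2\ll\|Q\|^2,$$
and symmetrically. By Cauchy--Schwarz, the terms with both $e$ and $e'$ contribute $O(z^{-1}\|P\|\|Q\|)$. In the other terms we may include $x=x'$ at the same cost. Those with one of $e,e'$ then contribute $O(z^{-1/2}\|P\|\|Q\|)$, and the remaining ones give the main term. The second assertion follows from the second inequality in the same way.
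\end{proof}

\subsection{The rigidity theorem}
Suppose that we are given numbers $u_x\in[1,2]$ and $\lambda_x\ge0$, constants $U$, $C$, $\Lambda_0$, $\Lambda\in[\frac12,1]$ and $c^0_\bj\ne0$, and real functions
$$\nu(t)\ge0,\quad L(t),\quad\Psi(t),\quad F(t,x),\quad\sigma(t,x)\qquad\text{with }|\sigma|\le C\nu.$$
A function is \emph{$\theta$-close to $\omega$} on a line, resp. a plane, if its difference from the constant $\omega$ has mean, resp. operator norm, at most $\theta$ in each product of cells. Consider the following conditions at a point $t$.
\begin{itemize}
\item[(a)] The faces through $t$ are sparse and $|L(t)-U|\le\theta$. On each unmarked line through $t$, the sums of $1/q_x$, $\lambda_x/q_x$ and $u_x\lambda_x/q_x$ over the marks meeting it are within $\theta$ of $\Lambda_0$, $\Lambda$ and $1$.
\item[(b)] If $\nu(t)>0$, then $n(t)\le C$, $\sum_xu_x=L(t)$ and $\sum_xF(t,x)=\Psi(t)$.
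\item[(c)] Let $x,x'$ be distinct marks of $t$, or $*$. On the lines and planes of $T_x\cap T_{x'}$ through $t$, the function $\nu$ is $\theta$-close to a constant $\le C$. If $x\ne*$, then $\sigma(\cdot,x)$ is $\theta$-close to $1$ when $x'=*$, and otherwise to a constant within $\eta$ of $(U-u_x)\lambda_{x'}$. The constants depend only on $x$ and $x'$.
\item[(d)] For each mark $x$ of $t$, the alternating sum of $F(\cdot,x)$ over a random cube in $T_x$ with corner $t$ vanishes with probability $\ge1-\theta$.
\item[(e)] Complete $t$ at random to a grid with one element in each cell. With probability $\ge1-\theta$, there are weights within $\theta$ of the $c_\bj^0$ which annihilate $\Psi$ and $bL$ for all low $b$. (Alternatively, $\Psi$ is low and $L$ is constant.)
\end{itemize}
A set $G\subset T$ is \emph{good} if these hold at all its points and moreover:
\begin{itemize}
\item[(f)] On each face meeting $G$, the mean of $1_{T\setminus G}$ is $\le\theta$. On each line meeting $G$, so is the mean of $\nu1_{T\setminus G}$.
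\end{itemize}

\begin{ppn}\label{rigid}
Let $\eta$ be small in terms of $|\mathcal A|$, $K$, the $c^0_\bj$ and $\max\lambda_x$. Let $\theta$ be small in terms of these, $C$ and $U$, and let $z\ge\theta^{-2}$. If $G$ is good, there is a low function $b$ such that $\Psi=bL$ and $F(t,x)=b(t)u_x$ on $G$.
\end{ppn}
\begin{proof}
Subtracting a pair $(bL,bu)$ preserves the hypotheses. So we may assume that $\sN=\|\Psi1_G\|+\|F1_G\|$ is minimal under such changes, and must show that $\sN=0$. Extend $\Psi$ and $F$ by zero outside $G$. Below, $\approx$ denotes equality up to $O(\theta^{1/4}\sN^2)$, while the constants in $\ll$ do not depend on $C$ or $U$.

Call a function \emph{elementary} if, on each product of cells, it depends only on the line in one fixed direction (marked or unmarked), and it vanishes on lines not meeting $G$.

Average the identity (d) over the cubes contained in $G$. By (f) and Cauchy--Schwarz, $F$ differs on $G$ from an alternating sum of its means over faces by an error whose square is $\ll\theta$ times the sum of the means of $F^2$ over these faces. Thus $F$ is approximated by a sum $\wt F=\sum_iF_i(t_{\hat\imath},x)$ of elementary functions with $\|F_i\|\ll\sN$. The error has norm $O(\theta^{1/2}\sN)$ on $G$. This holds for $\nu\,dt$ as well as $dt$, because $\nu$ has bounded means on lines. In the same way, (e) approximates $\Psi$ by a sum $\wt\Psi$ of elementary functions of norm $\ll\sN$. Put
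$$b=\sum_i\sum_x\frac{\lambda_x}{q_x}F_i(t_{\hat\imath},x),\qquad P=\wt F+(U-u)b-\wt\Psi.$$
The function $b$ is low, and $\|b\|\ll\sN$.

By (b), we have
$$\sum_x\int_{G\cap T_x}\sigma(t,x)P(t,x)\Bigl(\wt F(t,x)-\wt\Psi(t)+\sum_{x'\ne x}\wt F(t,x')\Bigr)\approx0.$$
Expand this into products of two elementary functions. For each product, first enlarge $G$ to the union of the lines or planes in the relevant directions which meet $G$. Then replace $\sigma$ by its constant, using (c). Finally enlarge the domain to $T$. Both enlargements are harmless by (f) and Cauchy--Schwarz.

Replacing the constant by $(U-u_x)\lambda_{x'}$ costs $\ll\eta\|P\|\sN$, by the moment bounds for $n$. By Lemma \ref{indep}, the terms with $x'$ then add up to $\langle P,(U-u)b\rangle$. The other terms give $\langle P,\wt F-\wt\Psi\rangle$. Hence
$$\|P\|\ll\eta\sN+O(\theta^{1/8}\sN).$$

Put $Q=\wt\Psi-Ub$. By Lemma \ref{indep} and (a),
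$$\langle P,\lambda Q\rangle\approx\int_TQ\bigl(b+(U\Lambda-1)b-\Lambda\wt\Psi\bigr)=-\Lambda\int_TQ^2,\qquad\int_TnQ^2\approx\Lambda_0\int_TQ^2.$$
So $Q$ satisfies the same bound as $P$, and so does $\wt F-ub=P+Q$. Subtracting $(bL,bu)$ therefore replaces $\sN$ by at most $\sN/2$. By minimality, $\sN=0$.
\end{proof}

\subsection{Existence of good sets}
\begin{lem}\label{clean}
Fix $\theta$ and let $z\to\infty$. Suppose that {\rm(a)--(e)} hold outside a set $Z_0$ with $\int_{Z_0}(1+\nu)=o(1)$, and that {\rm(c)} holds there with $o(1)$ in place of $\theta$. Then there is a good set of measure $1-o(1)$.
\end{lem}
\begin{proof}
The \emph{kind} $\tau$ of a face records its fixed indices and whether it is marked. A kind becomes coarser when an index is freed or the mark is forgotten. Choose thresholds $\theta_\tau\le\theta$, much smaller for coarser kinds.

Start with $Z=Z_0$. Call a face \emph{heavy} if the mean of $1_Z$ on it exceeds its threshold, using $(1+\nu)1_Z$ on lines. While some heavy face is not contained in $Z$, select a coarsest one and add it to $Z$. At the end, $T\setminus Z$ is good. Let $m_\tau$ be the total measure of the selected faces of kind $\tau$, and $m=\sum m_\tau$. We must show that $m=o(1)$.

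A selected face $\phi$ has a point outside $Z_0$, so it and all coarser faces containing it are sparse. When $\phi$ is selected, no coarser face containing it is heavy. The set $Z\cap\phi$ is then covered by $Z_0$, by selected faces inside $\phi$, and by other selected faces $\psi$. For such a $\psi$, let $\chi$ be the face which keeps only the fixed entries and the mark common to $\phi$ and $\psi$. It is strictly coarser than $\phi$.

Fix the kinds of $\phi$, $\psi$ and $\chi$, so that $\psi$ determines $\chi$. Consider the set of all $\psi$ selected before the step at which their $\chi$ first becomes heavy. It contains every $\psi$ relevant above. These faces cover each sparse $\chi$ with mean multiplicity $O(\theta_\chi^{1/2})$.

Their mean multiplicity on $\phi$ equals that on $\chi$ if $\phi$ and $\psi$ carry the same mark or none. Otherwise the two agree up to an error of norm $o(m^{1/2})$, by Lemma \ref{indep}. On lines weighted by $\nu$, condition (c) gives the same upper bound outside $Z_0$, up to a factor $C$.

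By the choice of thresholds, the main terms account for less than $\theta_\tau/2$. Summing over the selected $\phi$ of kind $\tau$, we obtain
$$\tfrac12\theta_\tau m_\tau\le o(1)+O\Bigl(\sum_{\tau'\text{ finer than }\tau}m_{\tau'}\Bigr)+o(m).$$
Induction from the finest kinds gives $m=o(1)+o(m)$, as required.
\end{proof}

\end{document}
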